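\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\title{Universal dynamics and robust hyperchaos\\ in the Mackey--Glass equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Mackey--Glass equation
$y'(t)=-y(t)+\beta\frac{y(t-\tau)}{1+y^n(t-\tau)}$,
with any fixed exponent $n\ge4$, reproduces every finite-dimensional flow.
Given a vector field pointing into a ball, there is an open set of parameters $(\beta,\tau)$ for which a Poincar\'e map has a trapping region with the following property. In suitable coordinates, the map is as $C^1$-close as we wish to the product of the time-one map of the vector field, the identity of a circle, and the zero map.
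Consequently, for every $k$ there are open sets of parameters and of initial functions such that every solution has at least $k$ positive Lyapunov exponents.
The nonlinearity is not modified, and no computer assistance is used.
\end{abstract}

\section{Introduction}\label{sec1}

The subject of this paper is the delay differential equation
\begin{equation}\label{E}\tag{$E_f$}
y'(t)=-y(t)+\beta f\left(y(t-\tau)\right),\qquad f(\xi)=\frac{\xi}{1+\xi^n},
\end{equation}
with positive parameters $\beta,\tau,n$. Mackey and Glass \cite{MG} proposed it in 1977 as a model of blood cell production, and found irregular solutions numerically.

Monotone feedback excludes such behavior \cite{MPS}. For the unimodal $f$ above, simulations show several routes to chaos \cite{DH}. Farmer \cite{Farmer} observed attractors whose dimension and number of positive Lyapunov exponents grow with the delay, and \eqref{E} has since been a standard example of high-dimensional chaos.

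Rigorous work has explained little of this. Chaotic invariant sets are known for specially constructed nonlinearities \cite{HW,LW}; see the survey \cite{Walther}. For \eqref{E} itself, homoclinic orbits have been computed numerically \cite{HLM}, the dimension of the global attractor has an upper bound linear in $\tau$ \cite{Anikushin}, and the recent paper \cite{BGV} lists a proof of chaos as an open problem. Passing to the limit $n\to\infty$, the papers \cite{BKV,BKSZ} obtained stable periodic orbits, some of which look chaotic in plots. By the same method, Benedek and Krisztin \cite{BK} found connecting orbits for the feedback $\xi^2/(1+\xi^n)$, and raised the possibility of complex dynamics in their limit sets.

These stable orbits point to a further difficulty. A horseshoe need not attract anything, and it can coexist with convergence of typical solutions to a periodic orbit. To account for observed chaos one wants instability of \emph{all} solutions in an open set, persisting when the parameters are changed. We prove that \eqref{E} has this property, with any number of unstable directions. It follows from a stronger fact: every finite-dimensional flow occurs approximately in \eqref{E}.

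Let $B^d$ be the closed unit ball of $\R^d$. Let $X$ be a smooth vector field on $\R^d$ that points inward on $\partial B^d$, and let $X^t$ be its flow. We say that a $C^1$-map $G$, defined on an open subset of an affine Banach space, \emph{$\varepsilon$-realizes} $X$ if there exist an integer $j\ge1$, a Banach space $Z$ with closed unit ball $B_Z$, and a $C^1$-diffeomorphism $\Psi$ from a neighborhood of $B^d\times S^1\times B_Z$ onto an open set, with $D\Psi$ and $D\Psi^{-1}$ bounded, such that the $C^1$-distance on $B^d\times S^1\times B_Z$ between $\Psi^{-1}\circ G^j\circ\Psi$ and
\begin{equation}\label{model}
(x,\vartheta,z)\mapsto\left(X^1(x),\vartheta,0\right)
\end{equation}
is less than $\varepsilon$. For small $\varepsilon$, the map $G^j$ then sends $\Psi(B^d\times S^1\times B_Z)$ into its interior.

The phase space of \eqref{E} is the set $C^+$ of positive functions in $C([-\tau,0],\R)$, and $y_t(s)=y(t+s)$. Phase spaces for different delays are identified by rescaling time. A \emph{Poincar\'e map} is a return map, not necessarily the first one, to a hyperplane $\{\psi:\psi(0)=\mathrm{const}\}$, with transversal return at a time greater than $\tau$.

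\begin{theorem}\label{thm:univ}
Let $n\ge4$, a vector field $X$ as above, and $\varepsilon>0$ be given. For every sufficiently large $\beta$ there is a $\tau>0$ such that a Poincar\'e map of \eqref{E} $\varepsilon$-realizes $X$. The conclusion persists under small changes of $(\beta,\tau,n)$.
\end{theorem}

The second main result gives robust hyperchaos.

\begin{theorem}\label{thm:hyper}
Let $n\ge4$ and $k\in\N$. For every sufficiently large $\beta$ there is a $\tau>0$ such that the following holds for all parameters near $(\beta,\tau,n)$. There exist a nonempty open set $\mathcal U\subset C^+$ and $\lambda>0$ such that, along every solution starting in $\mathcal U$, the variational equation has a $k$-dimensional space of solutions whose nonzero elements satisfy
$$\liminf_{t\to\infty}\frac1t\ln\|v_t\|\ge\lambda .$$
In particular, no solution starting in $\mathcal U$ tends to a linearly stable stationary point or periodic orbit.
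\end{theorem}

The customary exponents $n=9.65$ and $n=10$ are covered. However, $\beta$ is large, $\tau$ is of order $\ln\beta$, and our open sets are very small. Nothing is claimed for the customary value $\beta=2$, and we do not construct physical measures.

The proof passes through the maps
\begin{equation}\label{R}\tag{$R$}
x_j\mapsto x_j+\rho_j\left(e^{x_{j-1}}-e^{x_j}\right),\qquad j\in\Z/K\Z,\quad \rho_j>0,
\end{equation}
restricted to an invariant hyperplane $\sum x_j/\rho_j=\mathrm{const}$. We call them \emph{Ricker rings}. For large $\beta$, equation \eqref{E} has solutions made of $K$ cells separated by almost immobile walls. In each cell a spike is born, follows a long unstable itinerary, gives the next wall a tiny push, and disappears. The instability compensates for the weakness of the push, and the widths of the cells evolve approximately by \eqref{R}. The coefficient $\rho_j$ is set by the itinerary in cell $j$. In this way the initial function supplies as many parameters as we need. A separate argument shows that Ricker rings realize every vector field.

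Several ideas come from elsewhere. Our notion of universality is modelled on that of Turaev \cite{Turaev}. Vector fields were realized on invariant manifolds in \cite{Polacik,FM,Vakulenko}, for classes of equations whose coefficients or nonlinearities may be chosen freely. Logarithmic large-parameter limits are used in \cite{KMR,TTMS}. Balancing a long expansion against a small quantity is familiar from homoclinic tangencies \cite{PT}. The drift of weakly interacting pulses with internal chaotic dynamics was studied by Turaev and Zelik \cite{TZ}.

Section~\ref{sec2} contains general tools, and Section~\ref{sec3} treats Ricker rings. Section~\ref{sec4} constructs piecewise linear solutions of a limiting equation, and Section~\ref{sec5} describes nearby solutions of \eqref{E}. The theorems are proved in Sections~\ref{sec6} and~\ref{sec7}.

\section{Preliminaries}\label{sec2}

An ordinary differential equation $\varepsilon$-realizes $X$ if one of its time-$t$ maps does. A class of maps or equations is \emph{universal} if, for all $X$ and $\varepsilon$, some member $\varepsilon$-realizes $X$. Products carry the maximum norm.

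\begin{proposition}\label{prop:transfer}
\begin{itemize}
\item[(i)] Let a finite-dimensional map $G$ $\varepsilon$-realize $X$. There are a compact set $\Omega$ and $\varepsilon_0>0$ such that, for any Banach space $Z$, every map that is $\varepsilon_0$-close in $C^1$ to $(x,z)\mapsto(G(x),0)$ on $\Omega\times B_Z$ also $\varepsilon$-realizes $X$.
\item[(ii)] Consider $\dot x=g_1(x,u,\eta)$, $\eta\dot u=g_2(x,u,\eta)$, where $g_1,g_2$ converge locally in $C^2$ as $\eta\to0$. Let $u=h(x)$ be a smooth family of exponentially stable zeros of $g_2(x,\cdot,0)$. If $\dot x=g_1(x,h(x),0)$ $\varepsilon$-realizes $X$, then so does the full system for small $\eta>0$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i), use the chart $\Psi\times\mathrm{id}$; only finitely many iterates of a compact set are involved. For (ii), take a large fixed multiple of $u-h(x)$ as the coordinate $z$. Tikhonov's theorem (see \cite{Fenichel}), applied to the system together with its variational equation, shows that the time-$t$ map converges in $C^1$ to the reduced time-$t$ map times zero. Now apply (i).
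\end{proof}

In particular, realization is a $C^1$-open property.

From now on $n\ge4$ is fixed, and
$$\nu=n-1,\qquad \mu=\nu/n,\qquad c=1-1/\nu,\qquad L=\ln\beta .$$
Put $w=\ln y$ and $\varphi(w)=L+w-\ln(1+e^{nw})$. Then $-\nu<\varphi'<1$, and \eqref{E} becomes
\begin{equation}\label{voc}
e^{w(t)+t}=e^{w(t_0)+t_0}+\int_{t_0}^te^{\varphi(w(s-\tau))+s}\,ds .
\end{equation}
Writing $w(Lt)=LU(t)$, $\tau=LT$ and letting $L\to\infty$ leads to the \emph{limiting equation}
\begin{equation}\label{Einf}\tag{$E_\infty$}
U(t)+t=\max_{s\le t}\left\{\phi(U(s-T))+s\right\},\qquad \phi(u)=1+\min\{u,-\nu u\}.
\end{equation}

\begin{proposition}\label{prop:basic}
\begin{itemize}
\item[(i)] The map $w_0\mapsto w|_{[0,j\tau]}$ has derivative of norm at most $\nu^j$. Its second derivative is bounded in terms of $j$ and $n$ only.
\item[(ii)] Let $U$ be a Lipschitz solution of \eqref{Einf}. If $|\tau/L-T|\le\eta$ and $|w(Lt)/L-U(t)|\le\eta$ on $[-\tau/L,0]$, then $|w(Lt)/L-U(t)|\le C(\eta+L^{-1}\ln L)$ on any given bounded interval of positive times.
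\item[(iii)] If $-1\le w'\le n$ on $[0,\tau]$, then the same holds on $[0,\infty)$.
\end{itemize}
\end{proposition}

\begin{proof}
All three statements follow by the method of steps. The first two derivatives of $h\mapsto\ln\int e^h$ are a mean and a covariance, and $\varphi''$ is bounded. This gives (i). For (ii), note that $|\varphi(Lu)-L\phi(u)|\le\ln2$ and estimate the integral in \eqref{voc} by the maximum of the integrand. For (iii), the identity
$$\left(e^{w+t}w'\right)'=\left(e^{w+t}\right)'\varphi'(w(t-\tau))\,w'(t-\tau)$$
shows that $w'(t)$ is an average of $w'(t_0)$ and of delayed values of $\varphi'(w)w'$. The bound $w'>-1$ always holds.
\end{proof}

We also use a consequence of Taylor's formula. If a map $H$ satisfies $\|H\|\le\delta\le1$ and $\|D^2H\|\le C$ on the unit ball around $z$, then
\begin{equation}\label{interp}
\|DH(z)\|\le(2+C)\sqrt\delta .
\end{equation}

\section{Results on Ricker rings}\label{sec3}

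The notation introduced in the two proofs of this section is local to them.

\begin{proposition}\label{prop:riccati}
The systems
\begin{equation}\label{ric}
\dot y_i=b_i-y_i^2+c_iy_{i-1}+s\sum_{j=1}^ky_j,\qquad 1\le i\le k,
\end{equation}
with $k\in\N$, $b_i,c_i\in\R$, $c_1=0$ and $s>0$, form a universal class.
\end{proposition}

\begin{proof}
{\it Step 1: Scalar feedback.} Let $H$ be the $2d\times2d$ matrix with $-1$ on the diagonal, $1$ on the subdiagonal and zeros elsewhere. Consider
\begin{equation}\label{lure}
\dot x=Hx+F(x)e_1 .
\end{equation}
The pair $(H,e_1)$ is controllable, so a linear $F=F_0$ produces the eigenvalues $\pm i,\dots,\pm di$. For $F=F_0+\eta F_1$, a linear change of variables gives $\dot z_l=ilz_l+\eta F_1$, $1\le l\le d$. Where $z_1\ne0$, write $z_l=e^{il\vartheta}\zeta_l$ with $\zeta\in(0,\infty)\times\C^{d-1}$. For a vector field $V$ on this half-space take
$$F_1=2\,\mathrm{Re}\sum_lV_l(\zeta)e^{il\vartheta}.$$
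The time-$2\pi$ map is then $(\zeta,\vartheta)\mapsto(\zeta+2\pi\eta V(\zeta),\vartheta)+O(\eta^2)$ in $C^1$. For $\eta=1/(2\pi j)$, its $j$-th iterate converges in $C^1$ to $(V^1(\zeta),\vartheta)$. Let $V$ be a translate of the product of $X$ with a strong linear contraction of $\R^{d-1}$. Then \eqref{lure} $\varepsilon$-realizes $X$, at a time $t$ so large that $\|e^{tH}\|<\varepsilon$.

{\it Step 2: Ridge functions.} On a given ball, the span of the functions $\sqrt{1+\ell\cdot x}$ with small $\ell$ is $C^1$-dense. Indeed, differentiation with respect to $\ell$ at $0$ yields all monomials (compare \cite{Pinkus}). So we may assume $F(x)=\sum_jw_j\sqrt{1+\ell_j\cdot x}$.

Let $S_j$ be the lower triangular Toeplitz matrix with last row $\ell_j$. It commutes with $H$. Consider
\begin{equation}\label{copies}
\dot x=Hx+qe_1,\qquad \dot v^j=Hv^j+qS_je_1,\qquad q=\sum_jw_j\sqrt{1+v^j_{2d}} .
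\end{equation}
The differences $v^j-S_jx$ satisfy $\dot z=Hz$, and where they vanish we recover \eqref{lure}. Taking large multiples of them as coordinates, we see that \eqref{copies} $\varepsilon$-realizes $X$.

By Proposition~\ref{prop:transfer}(ii), we may replace the square roots by variables $u_j$ with
$$\eta\dot u_j=1+v^j_{2d}-u_j^2$$
for a small fixed $\eta$. After a perturbation, all $w_j$ are nonzero, and so is the coefficient $\sigma_i$ of $q$ in each scalar equation of \eqref{copies}.

{\it Step 3: Scaling.} The substitution $y_i=\alpha_i/2+\lambda_iv_i$ turns \eqref{ric}, with new arbitrary constants $b_i,c_i$, into
$$\dot v_i=b_i-\alpha_iv_i-\lambda_iv_i^2+c_iv_{i-1}+\frac s{\lambda_i}\sum_j\lambda_jv_j .$$
Order the variables as $x,v^1,u_1,\tilde u_1,v^2,u_2,\tilde u_2,\dots$, where the $\tilde u_j$ are new. Let $s=\delta^2$. Choose $\lambda_i=\delta/\sigma_i$ for the components of $x$ and $v^j$, $\lambda_i=1/\eta$ for $u_j$, and $\lambda_i=w_j/\delta$ for $\tilde u_j$. With the evident choices of $\alpha_i,b_i,c_i$ we obtain the equations of Step 2 up to $O(\delta)$, where now
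$$q=\sum_jw_j\tilde u_j,\qquad \delta^2\dot{\tilde u}_j=u_j-\tilde u_j+O(\delta).$$
Let $\delta\to0$ and apply Proposition~\ref{prop:transfer}(ii).
\end{proof}

\begin{proposition}\label{prop:ricker}
The Ricker rings of odd length form a universal class.
\end{proposition}

\begin{proof}
{\it Step 1: An intermediate system.} For $\Gamma,\Gamma',\kappa_i>0$ and $i\in\Z/k\Z$, consider
\begin{equation}\label{buffer}
\dot y_i=b_i-y_i^2\pm\Gamma'\kappa_iy_{i-1}+P_i,\qquad
\dot P_i=\kappa_i\left(P_{i-1}-P_i+\Gamma\dot y_{i-1}\right)
\end{equation}
on the invariant hyperplane $\sum P_i/\kappa_i=\Gamma\sum y_i$.

Let \eqref{ric} $\varepsilon$-realize $X$. We may assume $c_i\neq0$ for $i>1$. Set $\kappa_1=s/\Gamma$. For $i>1$ set $\kappa_i=|c_i|/\Gamma'$ and use the sign of $c_i$. Suppose that
\begin{equation}\label{Gammas}
\Gamma\to0,\qquad\Gamma'/\Gamma\to0 .
\end{equation}
Then $\Gamma'\kappa_1\to0$, the hyperplane gives $P_1=s\sum y_i+o(1)$, and $\Gamma'\dot P_i=|c_i|(P_{i-1}-P_i)+o(1)$ for $i>1$. By Proposition~\ref{prop:transfer}(ii), system \eqref{buffer} eventually $\varepsilon$-realizes $X$. It remains to obtain \eqref{buffer} from Ricker rings, with constants satisfying \eqref{Gammas}.

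{\it Step 2: The second iterate.} Let $x^+$ be the image of $x$ under \eqref{R}, and let $\Delta$ denote the increment under the second iterate. Put
$$\alpha_j=\frac1{\rho_j},\qquad \xi_j=\frac{x_j-x_j^+}2,\qquad q_j=\frac{e^{x_j}+e^{x_j^+}}2,\qquad A_j=q_j\tanh\xi_j .$$
Then $e^{x_j}=q_j+A_j$, and direct calculation gives
\begin{equation}\label{twostep}
2\alpha_j\xi_j=e^{x_j}-e^{x_{j-1}},\qquad
\alpha_j\Delta x_j=2(q_{j-1}-q_j)=\frac{2\Phi_j}{1+\tanh\xi_j},
\end{equation}
where $\Phi_j=q_{j-1}\tanh\xi_j-2\alpha_j\xi_j-A_{j-1}$. We regard $(q_{j-1},A_{j-1})$ as the input of element $j$, and $(q_j,A_j)$ as its output. For a constant input, the 2-periodic responses correspond to the zeros of $\Phi_j$, and they have $q_j=q_{j-1}$.

{\it Step 3: The ring.} We use $k$ groups of four consecutive elements, called buffer, oscillator, damper and fold. The buffer of group $i$ has $\rho=\kappa_i\delta/2$, where $\delta\to0$. The oscillator has a fixed $\rho$ slightly above $2$. For the input $(1,0)$ it is the Ricker map just after its supercritical period doubling, so it has an exponentially stable 2-cycle. The damper has a large fixed $\alpha=\bar\alpha$, so its 2-periodic response is unique and exponentially stable.

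For an input $(q,A)$ near $(1,0)$, these two elements therefore have a stable response with output $(q,\hat A(q,A))$. Choose the phase of the oscillator so that $\hat A(1,0)>0$. The equations $\Phi_j=0$ show that, at $(1,0)$,
$$\hat A\asymp|\hat A_A|\asymp1/\bar\alpha,\qquad \hat A_q=O(1/\bar\alpha)\qquad\text{as }\bar\alpha\to\infty .$$
Define $\xi_*>0$, $\theta=\tanh\xi_*$ and $\alpha_*=(1-\theta^2)/2$ by $\theta-2\alpha_*\xi_*=\hat A(1,0)$. Then $\theta\asymp\bar\alpha^{-1/3}$, and for a fold with $\alpha=\alpha_*$ the function $\Phi$ has a double zero at $\xi_*$. The fold of group $i$ gets $\alpha=\alpha_*+\alpha_i'\delta+\alpha_i''\delta^2$.

Reversing the phase of a group changes the signs of its $\xi$ and $A$. Let $s_i=\pm1$ be the phase of group $i$.

{\it Step 4: The limit $\delta\to0$.} We use three kinds of local coordinates. The buffer of group $i$ has $q=1+p_i$, and its fold has $\xi=s_i(\xi_*+u_i)$. The vector $z$ consists of the deviations of the oscillators and dampers from their stable responses to the current outputs of the buffers. For $\delta=0$ this change of variables is triangular, so it is invertible for small $\delta$. Let
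$$u_i=O(\delta),\qquad p_i=O(\delta^2),\qquad z=O(\delta^{5/2}).$$

By \eqref{twostep}, the buffer of group $i$ has $A=-\frac14\kappa_i\delta s_{i-1}\theta+O(\delta^2)$. Choose $\alpha_i'$ to cancel the resulting term of order $\delta$ in the function $\Phi$ of the fold. Then every fold has $\Phi=O(\delta^2)$ and $q=1+O(\delta^2)$. So the buffer has, more precisely,
$$A=-\tfrac14\kappa_i\delta s_{i-1}(\theta+2\alpha_*u_{i-1})+\mathrm{const}\cdot\delta^2+O(\delta^3).$$
For a fold, \eqref{twostep} gives $\Delta\xi=\Phi/\alpha_*^2+O(\delta^{5/2})$. Expanding $\Phi$, we find
\begin{equation}\label{du}
\alpha_*^2\Delta u_i=-2\alpha_*\theta u_i^2+(\theta-\hat A_q)p_i
+\tfrac12s_is_{i-1}\hat A_A\alpha_*\kappa_i\delta u_{i-1}
-2\alpha_i'\delta u_i+B_i\delta^2+O(\delta^{5/2}).
\end{equation}
The constant $B_i$ can be prescribed by the choice of $\alpha_i''$.

Next let $j$ be the buffer of group $i$, so that $j-1$ is a fold. From $q_j=\frac12e^{x_j}(1+e^{-2\xi_j})$ and \eqref{twostep} we get, up to $O(\delta^{7/2})$,
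$$\Delta p_i=\Delta x_j+\rho_j\alpha_*\Delta\xi_{j-1},\qquad
\Delta x_j=2\rho_j(p_{i-1}-p_i)-\rho_j\alpha_*(1-\tanh\xi_{j-1})\Delta\xi_{j-1}.$$
Hence
\begin{equation}\label{dp}
\Delta p_i=\kappa_i\delta\left(p_{i-1}-p_i+\tfrac12\alpha_*\theta\,\Delta u_{i-1}\right)+O(\delta^{7/2}).
\end{equation}
Finally, $z$ is mapped to $M_0z+O(\delta^3)$, where $M_0$ has spectral radius less than $1$.

Divide $u,p,z$ by $\delta,\delta^2,\delta^{5/2}$. All remainders are Taylor remainders of analytic functions, so the estimates hold in $C^1$ in the scaled variables. Put
$$y_i=\frac{2\theta u_i}{\alpha_*\delta}+\mathrm{const},\qquad P_i=\frac{2\theta(\theta-\hat A_q)p_i}{\alpha_*^3\delta^2},$$
with the constants chosen to complete the square in \eqref{du}. Up to $O(\delta^{3/2})$, equations \eqref{du} and \eqref{dp} are then Euler's scheme with step $\delta$ for \eqref{buffer}, where
$$\Gamma=\frac{\theta(\theta-\hat A_q)}{2\alpha_*}\asymp\bar\alpha^{-2/3},\qquad
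\Gamma'=\frac{|\hat A_A|}{2\alpha_*}\asymp\bar\alpha^{-1}.$$
Thus \eqref{Gammas} holds as $\bar\alpha\to\infty$. The phases $s_i$ give any signs for $i>1$.

For fixed $\bar\alpha$, the iterate of order $2\lfloor t/\delta\rfloor$ converges in $C^1$ to the time-$t$ map of \eqref{buffer} times zero. After subtracting a constant and dividing by $\delta$, the conserved sum $\sum\alpha_jx_j$ converges in $C^1$ to a nonzero multiple of $\sum P_i/\kappa_i-\Gamma\sum y_i$. So the convergence also holds on the invariant hyperplanes, and Proposition~\ref{prop:transfer}(i) applies.

To make the length odd, insert a stable element with $\alpha=3$ after the first buffer. This only multiplies the coupling $\Gamma'\kappa_1$ by $-1/5$, which does not affect Step 1.
\end{proof}

\section{Periodic solutions of the limiting equation}\label{sec4}

A \emph{trough} with \emph{walls} $l<r$ and \emph{spike} $(a,b)$ is the function
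\begin{equation}\label{trough}
U(t)=\max\left\{l-t,\ \min\{\nu(t-a),\,b-t\},\ \nu(t-r)\right\},\qquad l-1\le t\le r+1/\nu ,
\end{equation}
where $l\le a<r$ and $l<b<r$. We allow $b\le a$. In an \emph{empty} trough the middle term is absent, and we put $b=l$. We call $r-l$ the \emph{width} and $r-b$ the \emph{gap}.

If a solution of \eqref{Einf} vanishes at $t$, then $U(t+T)=1=\max\phi$, and earlier times no longer matter. So \eqref{Einf} can be solved separately between consecutive walls.

One delay after a trough we find a \emph{crest}. For $t\in[l,r]$,
$$U(t+T)=\begin{cases}1+U(t)&\text{if }U(t)\le0,\\ 1+\max\{a-t,\nu(t-b)\}&\text{if }a\le t\le b.\end{cases}$$
The crest consists of \emph{notches} $1+\max\{z-t,\nu(t-z')\}$, of \emph{depth} $q=\mu(z'-z)$. The left notch has $(z,z')=(l,a)$. The middle one, present if $a<b$, has $(z,z')=(a,b)$. The right one has $(z,z')=(b,r)$. An empty trough produces only the right notch.

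Suppose that all depths are less than $1$, and that the crest is flanked by two troughs. Then $U(t+T)$ is positive on $(l-1/\nu,r+1)$ and vanishes at the ends. Applying $\phi$ to a notch gives a peak with slopes $\nu$ and $-\nu^2$ and with height
$$\psi(q)=1-\nu(1-q).$$
The running maximum in \eqref{Einf} replaces the slope $-\nu^2$ by $-1$. It follows that $U(t+2T+c)$ is, on $[l-1,r+1/\nu]$, the maximum of the same two walls and of one spike $(z,z+\psi(q)/\mu)$ for each notch. A spike ending to the left of $l$ is \emph{hidden} by the wall.

If only one spike is not hidden, we again have a trough, and we call the corresponding notch \emph{active}. For an active middle or right notch, the new spike is
\begin{align}
a'&=a,& b'&=\nu b-(\nu-1)a-nc,\label{moveM}\\
a'&=b,& b'&=\nu r-(\nu-1)b-nc,\label{moveR}
\end{align}
respectively.

Define the \emph{level} of a point $z$ as $1-\mu(r-z)$. Let $\theta_0$ and $\theta$ be the levels of $l$ and $a$, and let $h=\mu(b-a)$ be the height of the spike. The spikes produced by the left, middle and right notches end at the levels
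\begin{equation}\label{ends}
\theta_0+\psi(\theta-\theta_0),\qquad \theta+\psi(h),\qquad 1-(\nu-1)(\theta+h).
\end{equation}

A \emph{block} of length $j$ consists of the $j$ troughs obtained by one move \eqref{moveR} followed by $j-1$ moves \eqref{moveM}. They have a common $\theta$, called the level of the block, and heights $1-\nu\theta,\dots,1-\nu^j\theta$. Their gaps are
\begin{equation}\label{gaps}
(\nu-1)\theta/\mu,\ \dots,\ (\nu^j-1)\theta/\mu .
\end{equation}
The next block has level $Q_j(\theta)=1-(\nu^j-1)\theta$.

Take integers $m\ge6$, $M\ge3m$, $J\ge1$ and $0\le p\le P$. The \emph{itinerary} with label $p$ starts from an empty trough and consists of:
\begin{itemize}
\item a \emph{first block}, of length $M$;
\item the \emph{ordinary blocks}: $J$ of length $m$, then $4p$ more of length $m$, then $2(P-p)$ of length $2m$;
\item a \emph{last block}, of length $M-1$ and level $\theta_*=\frac65\nu^{-M}$, followed by an empty trough.
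\end{itemize}
The number of steps is $R=2M+Jm+4Pm$, which is independent of $p$. The levels are determined backwards from $\theta_*$ by the maps $Q_j^{-1}$. Ordinary levels lie in $[\frac12\nu^{-2m},2\nu^{-m}]$, so all levels are less than $0.01$. The level of the first block is $\theta_0$, and this fixes the width $(1-\theta_0)/\mu$. We have
\begin{equation}\label{theta0}
0.99\,\nu^{-M}\le\theta_0\le1.01\,\nu^{-M}.
\end{equation}
Call a trough \emph{high} if $h\ge3/5$.

\begin{proposition}\label{prop:U}
Let $K=2N+1\ge3$, and let $p_i$, $i\in\Z/K\Z$, be labels. For some $T>1$, equation \eqref{Einf} has a solution of period $R(2T+c)$ in which troughs, indexed by $i\in\Z$, alternate with crests, and the troughs $i,i+K,i+2K,\dots$ follow the itinerary $p_i$, for $-K\le i<0$. All hidden spikes end at levels below $-1/6$, and active notches have depth at least $3/5$.
\end{proposition}

\begin{proof}
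The first number in \eqref{ends} is always less than $-1$. Before a move \eqref{moveR} from a nonempty trough we have $|h|<0.01$, so the second number is less than $-1$ too. Every other nonempty trough has $\psi(h)\ge-1/5$, that is, $h\ge1-6/(5\nu)\ge3/5$. So it is high, and the third number is at most $-1/5$. At the end of the last block the second number is $\theta_*-1/5<-1/6$, so the next trough is empty. All depths are less than $1$, and all spikes of the itinerary end at levels in $(\theta_0,1)$.

Let $d_i$ be the width belonging to the label $p_i$, and let $T=\sum_{i=1}^Kd_i+K-(N+1)c$. Since $N+1$ and $K$ are coprime, this value of $T$ makes the relations
$$r_i=l_i+d_i,\qquad l_{i+N+1}=r_i+T+1,\qquad l_{i+K}=l_i+2T+c$$
solvable, uniquely up to translation. They imply $r_{i+N}=l_i+T-1/\nu$. Hence the crest produced by trough $i$ exactly fills the interval between troughs $i+N$ and $i+N+1$, and it produces trough $i+K$.
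\end{proof}

Normalize time by $l_0=1-1/(2\nu)$. The troughs with $(j-1)K\le i<jK$ form \emph{round} $j$, and those with a fixed residue modulo $K$ form a \emph{cell}. Rounds $0$ and $R$ are empty.

Let $g=(\nu-1)\theta_*/\mu$ be the first gap of the last block. By \eqref{gaps} and \eqref{theta0}, the gaps in the first block exceed $0.82g$, and the later gaps of the last block are at least $4g$. Note that $g\to0$ as $M\to\infty$.

\section{Solutions of \eqref{E} for large $\beta$}\label{sec5}

Define
$$I(B)=\int_0^\infty f(s^\nu+B/s)\,ds,\qquad E(G)=\ln\frac{I(e^{-G})}{I(0)},\qquad
\omega=2\tau+L-\frac{L-\ln n}\nu+\ln I(0).$$
We have $I'(B)=\int_0^\infty f'(s^\nu+B/s)\,ds/s=\ln(1/B)+O(1)$ as $B\to0$. Indeed, $f'=1+O(s^\nu+B/s)$ on $[B,1]$, and $f'(\xi)=O(\xi^{-n})$ controls the rest. Therefore
\begin{equation}\label{Easym}
E(G)\sim-E'(G)\sim Ge^{-G}/I(0)\qquad\text{as }G\to\infty .
\end{equation}

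Let $U$ be given by Proposition~\ref{prop:U}. A solution is \emph{$\eta$-close to $U$ in round $j+1$} if $|\tau/L-T|\le\eta$ and
$$\left|w(j\omega+Lt)/L-U(j(2T+c)+t)\right|\le\eta\qquad\text{for }0\le t\le2T+2 .$$
This assigns to each trough and notch a place on the time axis of \eqref{E}. In this section the solution is $\eta$-close to $U$ in the rounds considered and in the adjacent ones, with $\eta$ small compared with $g$.

The letter $\gamma$ denotes positive constants that depend \emph{only on $n$ and $m$}. We write $y\simeq\tilde y$ if $y/\tilde y=1+O(\beta^{-\gamma})$. Unless stated otherwise, constants in $O$-terms may depend on $K,P,M$, but not on $J$ or $L$.

\medskip
{\it Troughs.} From now on $l_i,r_i,a_i,b_i$ are quantities read from $y$. Let $l_i=w(t)+t$, where $t$ is the time at which the left wall of trough $i$ of $U$ has height $1-1/(2\nu)$. Define
\begin{equation}\label{defr}
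r_{i+N}=l_i+\tau-(L-\ln n)/\nu .
\end{equation}
Let $\mathcal N$ be the time interval on which the active notch producing trough $i$ lies at least $1/3$ below its top. Omitting the index $i$, put
\begin{equation}\label{defS}
S(t)=\beta\int_{s\le t,\ s-\tau\in\mathcal N}e^{s-t}f(y(s-\tau))\,ds,\qquad e^b=e^l+\lim_{t\to\infty}e^tS(t).
\end{equation}
For an empty trough, $S=0$ and $b=l$. We claim that
\begin{equation}\label{profile}
y(t)\simeq e^{l-t}+S(t)+e^{\nu(t-r)}\qquad\text{for } l-L+\frac L{3\nu}\le t\le r+\frac{2L}{3\nu}.
\end{equation}

In \eqref{voc} we may discard all times $s$ at which $\phi(U(s-T))+s$ is below $U(t)+t$ by a fixed margin. By Proposition~\ref{prop:U}, this applies to the notches with hidden spikes. It applies to the active notch before $\mathcal N$, because $\psi(1/3)\le-1$. It also applies after $\mathcal N$ and after the top of the left wall, where $\phi(U(s-T))+s$ falls with slope $1-\nu^2$.

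In particular, $y\simeq e^{l-t}$ for $-1+\frac1{4\nu}\le\frac{t-l}L\le-\frac1{4\nu}$, and there $f(y)\simeq y^{-\nu}$. Apply this to trough $i-N$. By \eqref{defr},
$$\beta f(y(s-\tau))\simeq ne^{\nu(s-r)}\qquad\text{for }-1+\frac5{4\nu}\le\frac{s-r}L\le\frac3{4\nu}.$$
The earlier part of that wall can again be discarded. Integration now gives \eqref{profile}.

\medskip
{\it Crests.} Write $\mathcal K[u](t)=\beta\int_{-\infty}^te^{s-t}f(u(s))\,ds$. Discarding early times in the same way, we obtain
\begin{equation}\label{crest}
y(t+\tau)\simeq V(t):=\mathcal K\left[e^{l-\cdot}+S+e^{\nu(\cdot-r)}\right](t)\qquad\text{for } l-\frac L{2\nu}\le t\le r+\frac{2L}{3\nu}.
\end{equation}
The intervals described by \eqref{profile} and \eqref{crest} cover the time axis.

For a high trough define $a$ by $e^a=\int e^sf(e^{l-s}+S(s))\,ds$, where the integral runs from $-\infty$ to the top of the spike. Near the top the integrand is negligible, and on the falling side of the spike $f(y(s))\simeq e^{\nu(s-b)}$. Hence, on the part of the middle notch at least $1/3$ below its top,
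\begin{equation}\label{middle}
V(t)\simeq\beta\left(e^{a-t}+n^{-1}e^{\nu(t-b)}\right).
\end{equation}

In parts (ii) and (iii) below, positions in round $j$ are measured from $j\omega$.

\begin{proposition}\label{prop:trans}
\begin{itemize}
\item[(i)] Up to $O(\beta^{-\gamma})$,
$$r_{i+K}=r_i+\omega+E(r_i-b_i),\qquad l_{i+K}=l_i+\omega+E(r_{i+N}-b_{i+N}).$$
\item[(ii)] The pair $(a,b)$ of a high trough equals $\mathcal F+O(\beta^{-\gamma})$. Here $\mathcal F$ is a function of the pair in the preceding high trough of the cell, and of the walls of the cell in the two or three rounds involved. In round $1$ it is a function of the walls alone. It is determined by $L$ and the moves made, commutes with translations, and has bounded first and second derivatives.
\item[(iii)] $\mathcal F$ differs by $O(\ln L)$ from the corresponding composition of the maps \eqref{moveM} and \eqref{moveR}, scaled by $L$. Their derivatives differ by $o(1)$, except for the component $a$ in the first block. That component may be taken to depend only on the preceding $a$ and the left walls.

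For moves into or within an ordinary block, $\mathcal F$ may be taken independent of the left walls. The derivatives then differ by at most $C/L$, where $C$ depends only on $n$ and $m$.
\item[(iv)] The error terms in (i) and (ii), as functions of the segment $w_t$ five rounds earlier, have derivatives of norm $O(\beta^{-\gamma})$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Evaluate \eqref{crest} at the time used to define $l_{i+N+1}$. Since $f\le1$, the times $s<r-L/3$ contribute at most $e^r\beta^{-1/3}$ to $\int e^sf\,ds$. At later times the argument of $f$ is $e^{b-s}+e^{\nu(s-r)}$. Extending the integral to $\R$ and substituting $e^{s-r}$, we get
\begin{equation}\label{wall}
l_{i+N+1}=r_i+\tau+L+\ln I(e^{b_i-r_i})+O(\beta^{-\gamma}).
\end{equation}
Together with \eqref{defr}, this proves (i).

(ii) Start from \eqref{middle}, or from \eqref{crest} with $S=0$ for round $1$. Compute the following spikes and crests from \eqref{defS} and \eqref{crest} without error terms, until a high trough is reached. This defines $\mathcal F$. Moving the ends of the intervals of integration by $O(\eta L)$ has a negligible effect. So we attach these ends to the variables, and then $\mathcal F$ commutes with translations. The bounds on derivatives follow as in Proposition~\ref{prop:basic}(i).

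(iii) Let $\theta$ be the level of the new high trough. We make two simplifications. First we replace $f(V)$ by $V^{-\nu}$ on $\mathcal N$. The relative error is at most $V^{-n}\le\beta^{-n\theta+O(\eta)}$. Then we delete the term $e^{l-s}$. As $f$ is bounded and Lipschitz, this changes the integrals by $O(Le^l)$, a relative error $O(L\beta^{-(\theta-\theta_0)+O(\eta)})$.

Both errors are $O(\beta^{-\gamma})$ for ordinary blocks, and are bounded by negative powers of $\beta$ for the last block. In the first block we keep the wall in the definition of $a$ and in the initial empty trough. The remaining errors are again bounded by negative powers of $\beta$. By \eqref{interp}, the same is true of the errors in the derivatives.

{\it The move \eqref{moveM}.} Insert \eqref{middle} into \eqref{defS} and extend the integral beyond $\mathcal N$, which does not affect \eqref{profile}. A translation of the variable gives
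$$S(t)=e^{b'-t}\,\Theta(t-t_1),\qquad b'=\nu b-(\nu-1)a-ncL+\mathrm{const}.$$
Here $t_1-(a+\nu b)/n$ depends only on $L$, and $\Theta$ is the distribution function with density proportional to $e^s(e^{-s}+e^{\nu s})^{-\nu}$. On its rising side $S$ is a multiple of $e^{\nu(t-a)}$. If the new trough is high, the definition of $\omega$ then gives $a'=a+O(\beta^{-\gamma})$.

{\it The move \eqref{moveR}.} Now the spike is $S(t)=e^{b-t}\Theta(t-t_1)$ with $|b-t_1|<L/50$. Since $f(y)\simeq y$ inside the gap, the deep part of the right notch satisfies
$$V(t)\simeq\beta\left(e^{b-t}(t-b+\chi)+n^{-1}e^{\nu(t-r)}\right),\qquad
\chi=\lim_{t\to\infty}\left(\int_{-\infty}^t\frac{\Theta(s-t_1)}{1+S^n(s)}\,ds-t+b\right).$$
The function $\ln S$ is within a constant of a peak with slopes $\nu$ and $-1$, so $\int\min\{S,1/S\}\,ds$ is bounded. It follows that $\chi$ is a function of $b-t_1$ with bounded first and second derivatives, and that $\chi=\min\{0,b-t_1\}+O(1)$. For an empty trough the same formula holds with $b=l$ and a constant $\chi$.

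On this part of the notch $t-b+\chi\asymp L$. This gives \eqref{moveR} up to $O(\ln L)$, and shows that derivatives with respect to $\chi$ are $O(1/L)$.

Up to a constant, $b'=\ln\int e^sV^{-\nu}ds$. Let $\varkappa$ be the mean, with weight $e^sV^{-\nu}$, of the share of the first term in $V$. Then
$$\partial_bb'=-\nu\varkappa+O(1/L),\qquad \partial_rb'=\nu^2(1-\varkappa)+O(1/L).$$
Integrating $(e^sV^{-\nu})'$, whose boundary terms are negligible, gives
$$1+\nu\varkappa-\nu^2(1-\varkappa)=O(1/L).$$
Thus $\varkappa=1-1/\nu+O(1/L)$, and the two derivatives are $1-\nu$ and $\nu$ up to $O(1/L)$.

The integral defining $a'$ is concentrated where the new spike rises through $1$. The second term of $V$ is negligible up to that time. So, up to $O(\beta^{-\gamma})$, $a'-b$ is a function of $\chi$, and its derivative is $O(1/L)$.

For the same reason, in the first block $a'$ depends only on the left walls and the first term of $V$. There $a=l+\ln L+O(1)$ in round $1$, and $a'=a+O(1)$ afterwards.

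(iv) By Proposition~\ref{prop:basic}(i), solutions starting in the unit ball around the earlier segment remain close to $U$. So the estimates hold on that ball. Apply \eqref{interp} and decrease $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}\label{sec6}

{\it Step 1: Choice of the constants.} By Proposition~\ref{prop:ricker}, a Ricker ring of length $K=2N+1$ $\varepsilon$-realizes $X$. Relabel it so that the predecessor of $i$ is $i+N$. Let
$$\varrho=\left(\frac{\nu^m-1}{\nu^m+1}\right)^2 .$$
Since $\varrho\to1$ as $m\to\infty$, we may assume after a small perturbation that $\rho_i=\rho_*\varrho^{p_i}$, with $m\ge6$ and integers $0\le p_i\le P$. Let $x^*$ be a point of the invariant hyperplane of this ring.

Now $\gamma$ is determined. Take $M$ so large that $g<\gamma/20$; it will be increased once more at the end. For large $\beta$, let $J$ be the even integer with
$$(\nu^m-1)^J\le\beta^g<(\nu^m-1)^{J+2}.$$
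Let $U$ be the solution in Proposition~\ref{prop:U} with labels $p_i$.

In the limiting equation, the derivative of the first gap of the last block with respect to the width of cell $i$ is
$$\sigma_i=(\nu-1)(\nu^M-1)(\nu^m-1)^J(\nu^{2m}-1)^{2P}\varrho^{p_i}.$$
Thus $\delta=\rho_i/\sigma_i$ is independent of $i$, and $\delta\asymp\beta^{-g}$.

A round is shorter than $3\tau$. By Proposition~\ref{prop:basic}(i), during the whole itinerary any variation of $w$ grows at most by the factor
\begin{equation}\label{crude}
O(\nu^{3R})=O(\beta^{4g}).
\end{equation}

\medskip
{\it Step 2: Initial functions.} Let $D\in\R^K$ be near $(Ld_i)$. As in Proposition~\ref{prop:U}, the relations
$$r_i-l_i=D_{i\bmod K},\qquad l_{i+N+1}=r_i+\tau+L+\ln I(0)$$
and \eqref{defr} determine $\tau$ as $\sum D_i$ plus a constant depending on $L$. They determine all $l_i,r_i$ up to translation. Put
$$\mathcal E(D)(t)=\ln\sum_{i\in\Z}\mathcal K\left[e^{l_i-\cdot}+e^{\nu(\cdot-r_i)}\right](t-\tau),\qquad-\tau\le t\le0 .$$
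Fix the translation so that $t=0$ lies on the wall $l_0$ and $\mathcal E(D)$ belongs to the hyperplane
$$\Sigma=\left\{w:\ w(0)=\left(1-1/(2\nu)\right)L\right\}.$$

By construction, \eqref{profile} and \eqref{crest} hold on this initial interval with $S=0$. So Proposition~\ref{prop:trans} applies from the start. In the first five rounds, part (iv) holds for derivatives with respect to $D$ at fixed $\tau$, by the same proof.

\medskip
{\it Step 3: Choice of the delay.} Consider the solution starting from $\mathcal E(D)$. Let $\Delta_0=(D_i-Ld_i)$. For $1\le k\le J$, let $\Delta_k\in\R^K$ consist of the first gaps $r-b$ of the $k$-th ordinary blocks, minus $L$ times their values for $U$. Let $G_i$ be the first gap of the last block of cell $i$, and let $\Delta_{J+1}=(G_i-gL)$.

For a small $\eta_1>0$, define successively
$$\Omega_k=\{D:\ |\Delta_j|<\eta_1L\text{ for all }j\le k\}.$$
We claim that, for $D\in\overline{\Omega_k}$, the solution is $\eta$-close to $U$ until a few rounds after $\Delta_{k+1}$ is read, and that
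\begin{equation}\label{expand}
\Delta_{k+1}=\Lambda_k\Delta_k+O(\ln L).
\end{equation}
Here the $\Lambda_k$ are diagonal matrices whose diagonal entries are bounded and have modulus at least $2$.

The proof is by induction. There are $O(L)$ rounds, so by Proposition~\ref{prop:trans}(i) the walls, measured from $j\omega$ in round $j$, move by $o(1)$ in total. In the round where $\Delta_k$ is read, the spikes result from the move \eqref{moveR}. Hence \eqref{profile} and \eqref{crest} determine a whole segment of $w$, up to $O(\ln L)$, from the walls and the gaps. After division by $L$, this segment is within $C\eta_1+o(1)$ of $U$, where $C$ does not depend on $k$. Only a bounded number of rounds pass before $\Delta_{k+1}$ is read. So Proposition~\ref{prop:basic}(ii) gives the closeness if $\eta_1$ is small, and Proposition~\ref{prop:trans}(iii) gives \eqref{expand}.

By \eqref{expand}, $|\Delta_k|=\eta_1L$ on $\partial\Omega_k$. Excision and homotopy invariance of the Brouwer degree give
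$$\deg(\Delta_{k+1},\Omega_{k+1},0)=\deg(\Delta_{k+1},\Omega_k,0)=\pm\deg(\Delta_k,\Omega_k,0)=\pm1 .$$
Hence $\Delta_{J+1}$ takes every value of norm less than $\eta_1L$. By \eqref{Easym}, there is a $D^*$ with
\begin{equation}\label{center}
E(G_i)=\delta e^{x_i^*}\quad\text{for all }i,\qquad \Delta_{J+1}=O(\ln L).
\end{equation}
Reading \eqref{expand} backwards shows that all $\Delta_k$ are $O(\ln L)$ at $D^*$.

We fix the delay $\tau$ belonging to $D^*$. From now on, $\sum D_i=\sum D_i^*$.

\medskip
{\it Step 4: The widths are almost equal.} For a given cell, let $\xi_k=(a-r,b-r)$ in the first trough of the $k$-th ordinary block. By Proposition~\ref{prop:trans}, for $k<J$,
$$\xi_{k+1}=F(\xi_k)+O(\beta^{-\gamma}),\qquad DF=A+O(1/L),$$
where $F$ is the same for all cells, and
$$A(u_1,u_2)=\left(u_1+\nu^{m-1}(u_2-u_1)\right)(1,\,1-\nu).$$
The matrix $A$ has eigenvalues $0$ and $1-\nu^m$, so $\|A\|=\nu^m-1$ in a suitable norm. Since $J=O(gL)$, every product of $k\le J$ matrices $A+O(1/L)$ equals
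\begin{equation}\label{product}
A^k+O(g)(\nu^m-1)^k .
\end{equation}
Here and below, the constant in $O(g)$ \emph{does not depend on $M$}.

During the first block the walls move by $O(\beta^{-4g/5})$, because the gaps exceed $0.82g$ in the limiting equation. By Proposition~\ref{prop:trans}(ii), the gaps of the first block and $\xi_1$ are therefore, up to $O(\beta^{-4g/5})$, functions of $D_i$ that do not depend on the cell. By part (iii) and translation equivariance, their derivatives are within $o(1)$ of the limiting ones. For $\xi_1$ the limiting derivative is a nonzero multiple of the eigenvector $(1,1-\nu)$.

Suppose that $|D_i^*-D_j^*|>\beta^{-g/2}$. By \eqref{product}, for large $M$ the values of $\xi_k$ in these two cells would differ by at least $\mathrm{const}\cdot\beta^{g/4}$ at $k=\lfloor3J/4\rfloor$. This is impossible, as they are $O(L)$. So $|D_i^*-D_j^*|\le\beta^{-g/2}$.

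By \eqref{Easym}, the sums of $E(r-b)$ over the first block thus agree for all cells up to
\begin{equation}\label{firstkick}
O(\beta^{-4g/5}\beta^{-g/2})=o(\delta).
\end{equation}

\medskip
{\it Step 5: The return of the widths.} Introduce the coordinates
$$x_i=x_i^*-\sigma_i(D_i-D_i^*).$$
The condition $\sum D_i=\sum D_i^*$ says exactly that $x$ lies in the hyperplane of the ring. Let $x$ range over a fixed ball around $x^*$ that contains the compact set of Proposition~\ref{prop:transfer}(i).

Let a dot denote differentiation in a direction $\dot D$ with $|\dot D|=1$. By Proposition~\ref{prop:trans}(iv) and \eqref{crude}, the error terms contribute $O(\beta^{4g-\gamma})$ per round to derivatives. This remains negligible after a further amplification by $O(\beta^g)$.

In the first block the derivatives of the walls change by $o(1)$, so $\dot a=\dot l+o(1)$ by translation equivariance. Hence $\dot\xi_1$ is within $o(1)$ of its limiting value. Now apply \eqref{product}, and then Proposition~\ref{prop:trans}(iii) to the boundedly many remaining moves. This gives
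\begin{equation}\label{Gdot}
\dot G_i=\sigma_i\left(\dot D_i+O(g)+o(1)\right).
\end{equation}
It also shows that all gaps have derivatives $O(\beta^g)$. Since $|D-D^*|=O(\delta)$, continuation from $D^*$ proves that all $\Delta_k$ stay $O(\ln L)$. So these computations are valid on the whole ball.

By \eqref{Easym}, \eqref{center} and \eqref{Gdot},
$$E(G_i)/\delta=e^{x_i}+O(g)+o(1)\qquad\text{in }C^1\text{ with respect to }x .$$

Let $D'$ be the widths in round $R$. By Proposition~\ref{prop:trans}(i), $D_i'-D_i$ is, up to negligible errors, the sum of $E(r-b)$ over the itinerary of cell $i$ minus the same sum for cell $i+N$. Apart from $E(G_i)-E(G_{i+N})$, there are three contributions.
\begin{itemize}
\item The first blocks contribute $o(\delta)$ at $D^*$, by \eqref{firstkick}. The derivative of this contribution with respect to $D$ is $O(\beta^{-4g/5})$.
\item Ordinary blocks and empty troughs contribute $O(L\beta^{-\gamma})$, with derivative $O(L\beta^{4g-\gamma})$.
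\item The later troughs of the last blocks contribute $O(\beta^{-3g})$, with derivative $O(\beta^{-2g})$.
\end{itemize}
Multiplying by $-\sigma_i$, we conclude that
\begin{equation}\label{limit}
x_i'=x_i+\rho_i\left(e^{x_{i+N}}-e^{x_i}\right)+O(g)+o(1)\qquad\text{in }C^1 .
\end{equation}

\medskip
{\it Step 6: The remaining directions.} Choose a point on each of the $2N$ walls of the troughs $-N,\dots,-1$, at height $1/2$ in $U$. Let $Z$ be the space of continuous functions on $[-\tau,0]$ that vanish at these points and at $0$. The values of $\mathcal E(D)$ at the chosen points are, up to $O(\beta^{-\gamma})$ in $C^1$, an invertible affine function of $D$ whose linear part does not depend on $L$. So
$$(x,z)\mapsto\mathcal E(D)+\beta^{-\gamma/2}z,\qquad z\in Z,$$
is a chart of $\Sigma$.

Let $\Pi$ be the return to $\Sigma$ on the left wall of trough $RK$. It is transversal, since $w'=-1+o(1)$ there. We have $w'\le\nu+o(1)$ on $[0,\tau]$, so $w'$ stays bounded by Proposition~\ref{prop:basic}(iii). The equation $w'=-1+e^{\varphi(w(t-\tau))-w}$ then bounds the time derivatives of $w$ and of its variations. Therefore the image under $\Pi$, as a function of the segment five rounds earlier, has bounded first and second derivatives.

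Round $R$ is empty. By \eqref{profile}, \eqref{crest} and \eqref{wall}, the image is $\mathcal E(D')+O(\beta^{-\gamma})$, where $D'$ is adjusted by $O(\beta^{-\gamma})$ to have the correct sum. By \eqref{interp} and \eqref{crude}, the derivative of this error with respect to the initial function is $O(\beta^{4g-\gamma})$.

Hence the $z$-component of $\Pi$ is $O(\beta^{4g-\gamma/2})$ in $C^1$. By \eqref{crude} and its second-order analogue, the dependence of the $x$-component on $z\in B_Z$ is $O(\beta^{Cg-\gamma/2})$ in $C^1$, with an absolute constant $C$. For large $M$, both bounds tend to zero as $\beta\to\infty$.

Together with \eqref{limit}, this shows that $\Pi$ is within $O(g)+o(1)$, in $C^1$, of the Ricker ring times zero. Choose first $M$ and then $\beta$ large. By Proposition~\ref{prop:transfer}(i), $\Pi$ $\varepsilon$-realizes $X$.

Finally, once the delay is rescaled to $1$, the Poincar\'e map and its derivative depend continuously on $(\beta,\tau,n)$, uniformly on the bounded set considered. So the conclusion persists under small changes of the parameters. \qed

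\section{Proof of Theorem \ref{thm:hyper}}\label{sec7}

Take a flow in a Euclidean space with a hyperbolic attractor whose strong unstable bundle is one-dimensional, for example an embedded suspension of the Smale--Williams solenoid. Form the product of $k$ copies. After rescaling it and changing it away from the product attractor, we obtain a vector field $X$ pointing into a ball.

Over this attractor, $X^1$ has an invariant splitting $E^u\oplus E^{cs}$. The bundle $E^u$ is $k$-dimensional and uniformly expanded, and the iterates of $DX^1$ are bounded on $E^{cs}$. For the map \eqref{model}, add the $\vartheta$- and $z$-directions to $E^{cs}$. Some iterate of \eqref{model} then maps the closure of an open set $\mathcal V$ into $\mathcal V$, maps a cone field around $E^u$ on $\mathcal V$ strictly into itself, and expands the vectors of the cones by a factor greater than $2$.

These properties hold with uniform margins, so they persist under small $C^1$-perturbations. By Theorem~\ref{thm:univ} with small $\varepsilon$, they hold for an iterate $G$ of a Poincar\'e map of \eqref{E}, for all parameters in a neighborhood. Thus, at every point of $\Psi(\mathcal V)$, there is a $k$-dimensional subspace on which
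$$\|DG^jv\|\ge\mathrm{const}\cdot2^j\|v\|\qquad\text{for all }j .$$

The map $G$ extends to a $C^1$-map from a neighborhood of $\Psi(\mathcal V)$ in $C^+$ into the section. By continuity, on a smaller neighborhood $\mathcal U$ the extension takes values in $\Psi(\mathcal V)$, and its derivative maps some $k$-dimensional subspace injectively into the cone. So the same growth holds for initial functions in $\mathcal U$.

The return times of $G$ are bounded. Moreover, $DG^jv$ is the image of the solution of the variational equation, taken at the $j$-th return, under a uniformly bounded projection along the flow. This gives the asserted exponent $\lambda>0$. Along a solution tending to a linearly stable stationary point or periodic orbit, no variation grows exponentially, which proves the last statement. \qed

\end{document}
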